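\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\p{\mathbb{P}}
\newcommand\e{\mathbb{E}}
\newcommand\dd{\mathrm{d}}
\newcommand\cH{\mathcal{H}}
\newcommand\cC{\mathcal{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\ind[1]{\mathbf{1}_{\{#1\}}}

\title[Concave majorants of fractional Brownian fields]{Concave majorants of fractional Brownian fields and shocks in Burgers turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the concave majorant of a fractional Brownian field with an arbitrary continuous drift is locally polyhedral, for every Hurst index $H$ and in every dimension.
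Consequently, the inviscid Burgers equation started from fractional noise has isolated shocks, as observed numerically by She, Aurell and Frisch in 1992.
On the line we obtain an exact formula for the density of shocks, and show that shocks of mass at most $m$ have density of order $m^{1-H}$.
As an application, the concave majorant of $n$ samples of fractional Brownian motion has asymptotically a constant times $\log n$ faces.
\end{abstract}
\maketitle

\section{Introduction}
The concave majorant of Brownian motion is piecewise linear, with or without a parabolic drift~\cite{gro83,gro89}.
This fact determines the shock structure of the inviscid Burgers equation
\begin{equation}\label{eq:burgers}
\partial_t v+(v\cdot\nabla)v=0,\qquad v(\cdot,0)=-\nabla B,
\end{equation}
on the line with white noise initial data, that is, when $B$ is a Brownian motion.
The shocks are isolated, and the fraction of them with mass below $m$ is of order $\sqrt m$, see~\cite{AE} and the explicit formulas in~\cite{FM,gro89}.
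Related results hold for L\'evy potentials~\cite{abramson,bertoin}.
All these works rely on the Markov property.

She, Aurell and Frisch~\cite{SAF} studied~\eqref{eq:burgers} numerically when $B$ is a fractional Brownian motion of index $H\in(0,1)$, their initial data of `type~B'.
They found that the shocks again appear to be isolated.
Subsequent numerical and heuristic work, motivated by the adhesion model in cosmology, points to the small-mass exponent $1-H$ on the line and to a cellular structure in higher dimensions~\cite{VB,VDFN}.
For $H\neq1/2$ the rigorous results concern the tails of large shocks and velocities~\cite{molchan97,ryan}.
The companion conjecture of~\cite{SAF}, in which the velocity itself is a fractional Brownian motion, was settled in~\cite{molchan17}.
Recently, the local shape of the path at its maximum was described for $H<1/2$ in~\cite{monch}; this concerns one supporting line, whereas shocks involve all slopes at once.
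To the best of our knowledge, isolation of the shocks has been proved only for $H=1/2$ in dimension one.

The purpose of this paper is to prove it for all $H\in(0,1)$, together with its analogue in every dimension.
Our main result, Theorem~\ref{thm:main}, bounds all moments of the number of points at which the field touches its concave majorant with a slope in a bounded set.
The bound is uniform over continuous drifts.
It implies that the solution of~\eqref{eq:burgers} is affine on the cells of a locally finite tessellation, simultaneously at all positive times, see Theorem~\ref{thm:burgers}.
On the line, Theorem~\ref{thm:mass} expresses the mass function of the shocks through a conjugate fractional Brownian motion of index $1-H$, and confirms the small-mass exponent with bounds that match up to constants.
Theorem~\ref{thm:faces} extends the logarithmic law of Sparre Andersen~\cite{SA} for the number of faces from random walks to sampled fractional Brownian motion.

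The main argument is a change of measure.
Adding a small cone at a contact point makes that point optimal for a whole ball of slopes, and there is room for only boundedly many such balls.
Since $H<1$, the cone lies locally in the Cameron--Martin space, and the cost of adding it is a continuous function of its apex.
Counting vertices by showing that each typically occupies a definite amount of room is familiar from smoothed analysis of linear programs~\cite{DH}.
Cameron--Martin shifts of barriers are a standard tool for persistence probabilities~\cite{AD}.

Notation and Gaussian tools are collected in \S\ref{sec:prereq}, and the results on majorants and shocks are in \S\ref{sec:results}.
The moment bound is proved in \S\ref{sec:proof}, and the mass function is treated in \S\ref{sec:line}.
The application to sampled paths is given in \S\ref{sec:faces}, followed by some comments in \S\ref{sec:comments}.

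\section{Definitions and prerequisites}\label{sec:prereq}
\subsection{Fundamentals}
Fix $d\geq1$ and $H\in(0,1)$.
Let $B$ be the continuous centred Gaussian field on $\R^d$ with covariance
\[R(u,u')=\tfrac12\big(|u|^{2H}+|u'|^{2H}-|u-u'|^{2H}\big).\]
It is $H$-self-similar and has stationary increments, with spectral density $c_{d,H}|\omega|^{-d-2H}$.
Its values at distinct non-zero points form a non-degenerate vector.
The letters $c,C$ denote positive constants which may change from line to line. They depend on $d$, $H$ and the parameters indicated.

Let $\cH$ be the Cameron--Martin space of $B$, and let $W(h)$ be the Wiener integral of $h\in\cH$.
Thus $\e W(h)^2=\|h\|^2$ and $\e[W(h)B(u)]=h(u)$, and for measurable $G\geq0$
\begin{equation}\label{eq:CM}
\e\, G(B+h)=\e\big[G(B)\exp\big(W(h)-\|h\|^2/2\big)\big].
\end{equation}
Our functionals do not change when a constant is added to the path, so we identify $h$ with $h-h(0)$.
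With this convention translations are isometries of $\cH$.
A real function of the form $h(u)=\int(e^{i\ip u\omega}-1)g(\omega)\dd\omega$ belongs to $\cH$ whenever
\begin{equation}\label{eq:norm}
\|h\|^2=c_{d,H}^{-1}\int|g(\omega)|^2|\omega|^{d+2H}\dd\omega<\infty.
\end{equation}
These facts, and the standard bounds on Gaussian suprema used below, can be found in~\cite{AT,bogachev}.

We also need two inequalities for a non-degenerate centred Gaussian vector $X$ in $\R^n$.
By Pr\'ekopa's theorem~\cite{prekopa}, the map $b\mapsto\log\p(X_j<b_j\text{ for all }j)$ is concave.
By Harg\'e's theorem~\cite{harge}, if $A$ is a convex set of positive probability and $G$ is a convex function, then
\begin{equation}\label{eq:harge}
\e\big[G\big(X-\e[X\mid X\in A]\big)\,\big|\,X\in A\big]\leq\e\, G(X).
\end{equation}

\subsection{Cones and ramps}
\begin{lemma}\label{lem:cone}
For every $D>0$ there is $\varphi\in\cH$ with $\varphi(u)=-|u|$ for $|u|\leq D$, such that the stationary field $\xi(z)=W(\varphi(\cdot-z))$ has a continuous version.
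In particular, $\e\exp(\sup_{|z|\leq D}\xi(z))<\infty$.
\end{lemma}
\begin{proof}
Let $\varphi(u)=-|u|\chi(u)$, where $\chi$ is smooth, compactly supported and equal to $1$ for $|u|\leq D$.
Then $\varphi=\sum_{j\geq0}2^{-j}\varphi_1(2^j\cdot)$ with the test function $\varphi_1(u)=-|u|(\chi(u)-\chi(2u))$.
Summing the Fourier transforms gives $|\widehat\varphi(\omega)|\leq C(1+|\omega|)^{-d-1}$.
By~\eqref{eq:norm} we have $\varphi\in\cH$, and $\xi$ is stationary with spectral density at most $C(1+|\omega|)^{-d-2(1-H)}$.
Hence $\e(\xi(z)-\xi(z'))^2\leq C|z-z'|^{2-2H}$.
The claims follow from Kolmogorov's criterion and Fernique's theorem.
\end{proof}

Now let $d=1$.
For $s<t$ the ramp $h_{s,t}(u)=\min\{(u-s)^+,t-s\}$ corresponds to $g(\omega)=(e^{-it\omega}-e^{-is\omega})/(2\pi\omega^2)$.
So $h_{s,t}\in\cH$, and $\|h_{s,t}\|^2$ is a constant times $(t-s)^{2-2H}$.
Define the \emph{conjugate process} $\zeta$ by
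\[\zeta(0)=0,\qquad\zeta(t)-\zeta(s)=W(h_{s,t}).\]
It is a multiple of a fractional Brownian motion of index $1-H$, and we take its continuous version. This duality is classical, see e.g.~\cite{molchan03}.
The covariance of an increment of $\zeta$ and an increment of $B$ is the length of the overlap of the two intervals.
Therefore:
\begin{itemize}
\item the pair $(B,\zeta)$ has stationary increments;
\item $(r^{-H}B(r\,\cdot),r^{H-1}\zeta(r\,\cdot))$ has the law of $(B,\zeta)$ for every $r>0$;
\item the increments of $\zeta$ on $[s,\infty)$ are independent of the increments of $B$ on $(-\infty,s]$.
\end{itemize}
For $H=1/2$ we have $\zeta=B$.

\subsection{Contact points and the Burgers equation}
For a closed set $K\subset\R^d$, a continuous deterministic drift $f:K\to\R$ and a compact set of slopes $P\subset\R^d$, define the set of contact points
\[\cC(K,f,P)=\bigcup_{p\in P}\ \operatorname*{argmax}_{u\in K}\big\{B(u)+f(u)+\ip pu\big\}.\]
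The vanishing viscosity solution of~\eqref{eq:burgers} is given by the Hopf--Cole formula
\begin{equation}\label{eq:hopf}
v(x,t)=\frac{x-a(x,t)}t,\qquad a(x,t)\in\operatorname*{argmax}_{u\in\R^d}\Big\{B(u)-\frac{|x-u|^2}{2t}\Big\},
\end{equation}
which we take as its definition.
Let $\cA_t$ be the set of points $u$ which are maximizers in~\eqref{eq:hopf} for some $x$.
The set of such $x$ is called the \emph{cell} of $u$.

For $d=1$ the function $a(\cdot,t)$ is non-decreasing.
Its jumps are the \emph{shocks}, and the size of a jump is the \emph{mass} of the shock.
The process $a(x,t)-x$ is stationary in $x$.
Moreover, $a(\cdot,t)$ has the law of $ra(\cdot/r,1)$ with $r=t^{1/(2-H)}$, so it is enough to consider $t=1$.
The \emph{mass function} $\nu(A)$ is the expected number of shocks per unit length at time $1$ with mass in $A\subset(0,\infty)$.

\section{Main results}\label{sec:results}
\subsection{The number of contact points}
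\begin{theorem}\label{thm:main}
Let $K,P\subset\R^d$ be non-empty compact sets of diameter at most $D$, and let $f:K\to\R$ be continuous. Then
\[\e\big(\#\cC(K,f,P)\big)^k\leq(Ck^d)^k,\qquad k=1,2,\ldots,\]
where $C$ depends only on $d$, $H$ and $D$.
\end{theorem}
The proof is given in \S\ref{sec:proof}.
Note that $K$ may be a finite grid, and then the bound does not depend on the mesh.

\begin{corollary}\label{cor:poly}
Let $K$ be a convex body and $f$ a continuous function on $K$.
Almost surely, on every compact subset of the interior of $K$, the least concave majorant of $B+f$ is the minimum of finitely many affine functions and touches $B+f$ at finitely many points.
\end{corollary}
\begin{proof}
The majorant at $u$ equals $\inf_p\{\Phi(p)-\ip pu\}$, where $\Phi(p)=\max_K\{B+f+\ip p\cdot\}$.
On a compact subset $K'$ of the interior its supergradients lie in some cube $P=[-j,j]^d$.
Hence for $u\in K'$ the infimum may be taken over $P$, and all points of contact in $K'$ belong to $\cC(K,f,P)$.
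This set is a.s.\ finite for every integer $j$.
So $\Phi$ is affine on each piece of a finite polyhedral subdivision of $P$, and the infimum is attained at one of the finitely many vertices of this subdivision.
\end{proof}

Unbounded domains can be handled when the drift is confining.
For $\alpha>0$ put
\[M=\sup\{|u|:B(u)\geq\alpha|u|-1/\alpha\}.\]
Self-similarity and Gaussian concentration, applied on dyadic annuli, give
\begin{equation}\label{eq:M}
\p(M>x)\leq C\exp(-cx^{2-2H}),\qquad x\geq0.
\end{equation}

\begin{corollary}\label{cor:confine}
Suppose that $K$ is closed, $0\in K$, $f(0)=0$, and that $|p|\leq1/\alpha$ and $f(u)+\ip pu\leq1/\alpha-\alpha|u|$ for all $u\in K$, $p\in P$.
Then all points of $\cC(K,f,P)$ have norm at most $M$.
Moreover, $\e(\#\cC(K,f,P))^k$ is bounded by a constant depending only on $d,H,\alpha,k$.
\end{corollary}
\begin{proof}
The first claim follows by comparing a maximizer with the origin.
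Let $N_z$, $z\in\Z^d$, be the number of contact points for the domain $K\cap(z+[0,1]^d)$.
Then $\#\cC(K,f,P)\leq\sum_zN_z\ind{M\geq|z|-\sqrt d}$.
By Theorem~\ref{thm:main} and~\eqref{eq:M}, the $L^k$-norm of this sum is at most $C\sum_z\p(M\geq|z|-\sqrt d)^{1/(2k)}<\infty$.
\end{proof}

\subsection{Shock structure}
\begin{theorem}\label{thm:burgers}
Let $d\geq1$ and $H\in(0,1)$. Almost surely, for all $t>0$, the set $\cA_t$ is locally finite and its cells are convex polytopes forming a locally finite tessellation of $\R^d$.
In the interior of the cell of $u$ we have $v(x,t)=(x-u)/t$.
In particular, for $d=1$ the shocks are isolated.

The number of cells meeting the unit cube at time $1$ has finite moments of all orders.
\end{theorem}
\begin{proof}
Since $B(u)=o(|u|)$ at infinity, the maximizers in~\eqref{eq:hopf} stay bounded when $x$ does.
Conversely, let $u$ be a maximizer for $x\neq u$, and let $n$ be the unit vector pointing from $u$ to $x$.
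Comparison with $u+n$ gives $|x-u|\leq1/2+t(B(u)-B(u+n))$, so $x$ stays bounded when $u$ does.
Thus every bounded part of $\cA_t$ is contained in $\cC(K,-|\cdot|^2/(2t),P)$ for some centred balls $K,P$ of integer radii.
By Theorem~\ref{thm:main}, a.s.\ $\cA_t$ is locally finite for all rational $t$.

Let $u$ be a maximizer for $(x,t)$ and let $s<t$.
The function maximized for $(u+(s/t)(x-u),s)$ is obtained from the one for $(x,t)$ by subtracting $\frac12(1/s-1/t)|\cdot-u|^2$ and a constant.
Hence $\cA_t\subset\cA_s$, and local finiteness holds for all $t>0$.

Each cell is a bounded intersection of half-spaces, and distinct cells have disjoint interiors.
By the first paragraph, a bounded set meets finitely many cells, so the cells are polytopes.
The last claim is Corollary~\ref{cor:confine} with $K=\R^d$, $f=-|\cdot|^2/2$ and $P=[0,1]^d$.
\end{proof}

\subsection{The mass function}
\begin{theorem}\label{thm:mass}
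Let $d=1$, and let $a$ be the a.s.\ unique maximizer of $B(u)-u^2/2$ over $\R$. Then
\begin{equation}\label{eq:formula}
\nu(0,\infty)=\e\,\zeta(a),\qquad
\int\min\{1,m/\ell\}\,\nu(\dd\ell)=\e[\zeta(a)-\zeta(a+m)],\quad m>0.
\end{equation}
Furthermore,
\begin{equation}\label{eq:small}
c\,m^{1-H}\leq\nu(0,m]\leq C\,m^{1-H},\qquad 0<m\leq1.
\end{equation}
\end{theorem}
The proof is given in \S\ref{sec:line}.
The second identity in~\eqref{eq:formula} determines $\nu$, and by scaling the density of shocks at time $t$ is $t^{-1/(2-H)}\e\,\zeta(a)$.
For $H=1/2$ and $t=1/2$ this reduces to $\frac83\e\max_u(B(u)-u^2)\approx2.108$, the constant found in~\cite{gro11}.

\section{Proof of the moment bound}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By absorbing a linear function into $f$ we may assume that $|p|\leq D$ on $P$.
Write $Y=B+f$.
Fix $k\geq1$ and $\delta\in(0,1)$, and let $\Gamma$ be the set of points of the lattice $(\delta/\sqrt d)\Z^d$ within distance $\delta$ of $K$.
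For $z\in\Gamma$ and a continuous function $y$ on $K$ we make two definitions.
\begin{itemize}
\item $I_z(y)$ is the indicator that, for some $p\in P$, some maximizer of $y+\ip p\cdot$ lies within distance $\delta$ of $z$.
\item $V_z(y)$ is the volume of the set of $q$ with $|q|\leq D+2$ such that every maximizer $u$ of $y+\ip q\cdot$ satisfies $|u-z|<4\delta$.
\end{itemize}
Both are semicontinuous in $y$, and hence measurable.
A point of $K$ is within distance $4\delta$ of a bounded number of points of $\Gamma$.
So each $q$ contributes to a bounded number of the $V_z$, and
\begin{equation}\label{eq:volume}
\sum_{z\in\Gamma}V_z(y)\leq C\qquad\text{for all }y\text{ and }\delta.
\end{equation}

Take $z_1,\ldots,z_k\in\Gamma$, not necessarily distinct, and put $g(u)=-\frac1k\sum_{j=1}^k|u-z_j|$.
We claim that
\begin{equation}\label{eq:gain}
I_{z_i}(y)\leq Ck^d\,V_{z_i}(y+g),\qquad i=1,\ldots,k.
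\end{equation}
Indeed, let $u_i$ maximize $y+\ip p\cdot$, where $p\in P$ and $|u_i-z_i|\leq\delta$.
The concave function $g_i=-\frac1k\sum_{j\neq i}|\cdot-z_j|$ has a supergradient $\gamma_i$ at $u_i$ with $|\gamma_i|\leq1$.
Hence $u_i$ also maximizes $y+g_i+\ip{p-\gamma_i}\cdot$.
Suppose that $|q-(p-\gamma_i)|\leq1/(2k)$ and $|u-z_i|>3\delta$.
Then the value of $y+g+\ip q\cdot$ at $u$, minus its value at $u_i$, is at most
\[-\frac{|u-z_i|}k+\frac\delta k+\frac{|u-z_i|+\delta}{2k}<0.\]
Thus a ball of slopes of radius $1/(2k)$ contributes to $V_{z_i}(y+g)$, which proves~\eqref{eq:gain}.

Apply Lemma~\ref{lem:cone} with $D+1$ in place of $D$.
On $K$ the function $g$ agrees with the element $\frac1k\sum_j\varphi(\cdot-z_j)$ of $\cH$.
Its Wiener integral is $\frac1k\sum_j\xi(z_j)\leq\xi^*$, where $\xi^*$ is the supremum of $\xi$ over the closed $1$-neighbourhood of $K$.
By~\eqref{eq:gain} and~\eqref{eq:CM},
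\[\e\prod_{i=1}^kI_{z_i}(Y)\leq(Ck^d)^k\,\e\prod_{i=1}^kV_{z_i}(Y+g)\leq(Ck^d)^k\,\e\Big[e^{\xi^*}\prod_{i=1}^kV_{z_i}(Y)\Big].\]
The variable $\xi^*$ does not depend on $z_1,\ldots,z_k$, so we may sum over them using~\eqref{eq:volume}:
\[\e\Big(\sum_{z\in\Gamma}I_z(Y)\Big)^k\leq(Ck^d)^k\,\e\, e^{\xi^*}.\]
By stationarity of $\xi$, the last expectation is bounded in terms of $d,H,D$.
Finally, if $\cC(K,f,P)$ has at least $j$ points, then $\sum_zI_z(Y)\geq j$ for all small $\delta$.
Fatou's lemma, along a sequence $\delta\downarrow0$, completes the proof.
\end{proof}

\section{Jumps of the maximizer on the line}\label{sec:line}
From now on $d=1$.
We first count the jumps of the maximizer on a finite set, with bounds that do not depend on the set, and then pass to the limit.

\subsection{Sensitivity to a barrier}
Let $I\subset\R\setminus\{0\}$ be finite and $b\in\R^I$. Put
\[A=\{B(u)<b_u\text{ for all }u\in I\},\qquad\lambda_u=\frac{\partial}{\partial b_u}\log\p(A)\geq0,\qquad v_u=\e[B(u)\mid A].\]
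Differentiating~\eqref{eq:CM} along $\varepsilon h$ at $\varepsilon=0$ gives, for $h\in\cH$ with $h(0)=0$,
\begin{equation}\label{eq:mean}
\e[W(h)\mid A]=-\sum_{u\in I}\lambda_uh(u),\qquad\text{and in particular}\qquad v_u=-\sum_{u'\in I}R(u,u')\lambda_{u'}.
\end{equation}
With $\gamma=\min\{H,1-H\}$, the formula for $R$ shows that
\begin{equation}\label{eq:decay}
\varrho(u,u'):=\frac{R(u,u')}{|uu'|^H}\qquad\text{satisfies}\qquad|\varrho(u,u')|\leq C\exp\big(-\gamma\,\big|\log|u/u'|\big|\big).
\end{equation}

\begin{lemma}\label{lem:barrier}
Assume that $b_u\geq-\Theta|u|^H$ for all $u\in I$, where $\Theta\geq1$.
\begin{enumerate}
\item[(a)] For every $m>0$ we have $\sum_{m\leq|u|<em}\lambda_u\leq C\Theta m^{-H}$, where $C$ depends only on $H$.
\item[(b)] There are $c>0$ and $L>1$, depending only on $H$ and $\Theta$, such that if $0<m\in I$ and $b_m\leq cm^H$, then $\sum_{m/L\leq|u|\leq Lm}\lambda_u\geq cm^{-H}$.
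\end{enumerate}
\end{lemma}
\begin{proof}
Put $x_u=\log(|u|/m)$, and call $\{u\in I:i\leq x_u<i+1\}$ the $i$th block.

(a) The variable $\sup_{u\neq0}|B(u)|/(|u|^H(1+|x_u|))$ has a law which does not depend on $m$.
It is a.s.\ finite by the law of the iterated logarithm, and so it has finite mean by Fernique's theorem.
By~\eqref{eq:harge} and Markov's inequality, there is $C_1$ such that
\[\p\big(B(u)\leq v_u+\epsilon_u\text{ for all }u\in I\,\big|\,A\big)\geq1/2,\qquad\epsilon_u:=C_1|u|^H(1+|x_u|).\]
So lowering the barrier by $(b_u-v_u-\epsilon_u)^+$ at each $u$ reduces the probability of $A$ by a factor of at most $2$.
Concavity of $\log\p(A)$ in $b$ yields $\sum_u\lambda_u(b_u-v_u-\epsilon_u)^+\leq\log2$.
With weights $w_u=e^{-2\eta|x_u|}\leq1$, where $0<\eta\leq\gamma/2$ is chosen below, it follows that
\begin{equation}\label{eq:energy}
-\sum_uw_u\lambda_uv_u\leq\log2+C\Theta\sum_uw_u\lambda_u|u|^H(1+|x_u|).
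\end{equation}

Let $y_u=\sqrt{w_u}\,\lambda_u|u|^H\geq0$, let $Z_i$ be the sum of $y_u$ over the $i$th block, and let $S=\sum_iZ_i^2<\infty$.
By Cauchy--Schwarz, the right side of~\eqref{eq:energy} is at most $\log2+C_\eta\Theta\sqrt S$.
By~\eqref{eq:mean}, the left side equals
\[\sum_{u,u'}y_uy_{u'}\varrho(u,u')\sqrt{w_u/w_{u'}}.\]
We have $|\sqrt{w_u/w_{u'}}-1|\leq\eta|x_u-x_{u'}|e^{\eta|x_u-x_{u'}|}$.
Hence, by~\eqref{eq:decay}, removing the square root changes the sum by at most
\[C\eta\sum_{i,j}e^{-\gamma|i-j|/4}Z_iZ_j\leq C\eta S,\]
with $C$ independent of $\eta$.

What remains is the variance of $\sum_uy_u|u|^{-H}B(u)$.
The even part $B^e(u)=(B(u)+B(-u))/2$ is independent of the odd part, so this variance can only decrease when $B$ is replaced by $B^e$.
By concavity of $s\mapsto s^H$,
\[\e[B^e(u)B^e(u')]\geq\tfrac12\big(|u|^{2H}+|u'|^{2H}-(u^2+u'^2)^H\big)\geq(1-2^{H-1})\min\{|u|,|u'|\}^{2H}.\]
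All terms are therefore non-negative. Keeping only pairs from a common block shows that the variance is at least $cS$.
Now fix $\eta$ so small that $C\eta\leq c/2$.
Then~\eqref{eq:energy} gives $cS/2\leq\log2+C\Theta\sqrt S$, and so $Z_0\leq\sqrt S\leq C\Theta$. This proves~(a).

(b) Here constants may depend on $\Theta$.
Let $\Lambda_i$ be the sum of $\lambda_u|u|^H$ over the $i$th block.
By~(a), applied with $me^i$ in place of $m$, we have $\Lambda_i\leq C$ for all $i$.
The function $h(u)=m^{H-1}\min\{u^+,m\}$ has norm independent of $m$, and
\[\sum_u\lambda_uh(u)\leq C\sum_i\Lambda_ie^{-iH}\min\{e^i,1\}\leq C.\]
By~\eqref{eq:CM}, Jensen's inequality and~\eqref{eq:mean},
\[\p\big(B(u)+h(u)<b_u\text{ for all }u\in I\,\big|\,A\big)\geq\exp\Big(-\sum_u\lambda_uh(u)-\|h\|^2/2\Big)\geq c_1>0.\]
On this event $b_m-B(m)>m^H$, while $b_m-B(m)>0$ on all of $A$.
Thus $b_m-v_m\geq c_1m^H$.
If $b_m\leq c_1m^H/2$, then~\eqref{eq:mean} and~\eqref{eq:decay} give
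\[c_1/2\leq-m^{-H}v_m\leq C\sum_ie^{-\gamma|i|}\Lambda_i.\]
Since the $\Lambda_i$ are bounded, the terms with $|i|\leq i_0$ contribute at least $c_1/4$ for a suitable fixed $i_0$.
The claim follows with $L=e^{i_0+1}$.
\end{proof}

\subsection{Finite sets}
For a domain $K\subset\R$ and a drift $f$, let $a_K(p)$ be the largest maximizer of $B(u)+f(u)+pu$ over $K$.
It is non-decreasing in $p$.
For a compact interval $J$ and a function $w$ on $(0,\infty)$, write $S_K(w)$ for the sum of $w(\ell)$ over the jumps of $a_K$ in $J$, where $\ell$ is the size of the jump.

Let $K$ be finite.
For $z\in K$, the event $\{a_K(p)=z\}$ is a.s.\ the event that $B(z+u)-B(z)<b_u$ for all $u\in I$, where
\begin{equation}\label{eq:b}
I=(K-z)\setminus\{0\},\qquad b_u=f(z)-f(z+u)-pu.
\end{equation}
Denote the corresponding sensitivities by $\lambda_u(z,p)$.

\begin{lemma}\label{lem:finite}
Let $K$ be finite. For any function $h$ with $h(0)=0$, and $w(\ell)=(h(\ell)+h(-\ell))/\ell$,
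\begin{equation}\label{eq:rice}
\e\, S_K(w)=\int_J\sum_{z\in K}\p(a_K(p)=z)\sum_u\lambda_u(z,p)h(u)\,\dd p.
\end{equation}
Moreover, with $w_m(\ell)=\min\{1,m/\ell\}$,
\begin{equation}\label{eq:conj}
\e\, S_K(w_m)=\int_J\e\big[\zeta(a_K(p))-\zeta(a_K(p)+m)\big]\dd p,\qquad
\e\, S_K(1)=\int_J\e\,\zeta(a_K(p))\,\dd p.
\end{equation}
\end{lemma}
\begin{proof}
Put $Y=B+f$. For $z\in K$ consider the set of $p$ such that
\[Y(z+u)-Y(z)+pu+\varepsilon h(u)<0\qquad\text{for all }u\in I.\]
It is a possibly empty interval, with left and right endpoints
\[\max_{u<0}\frac{Y(z+u)-Y(z)+\varepsilon h(u)}{|u|}\qquad\text{and}\qquad\min_{u>0}\frac{Y(z)-Y(z+u)-\varepsilon h(u)}u.\]
Let $G(\varepsilon)$ be the sum over $z$ of the lengths of the intersections of these intervals with $J$.
It is Lipschitz in $\varepsilon$ with a deterministic constant.

Almost surely, no three points of the graph of $Y$ on $K$ are collinear, and $a_K$ does not jump at the endpoints of $J$.
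So for small $\varepsilon$ only the endpoints located at the jumps of $a_K$ in $J$ affect $G$.
At a jump from $z$ to $z+\ell$, the right endpoint for $z$ moves with velocity $-h(\ell)/\ell$, and the left endpoint for $z+\ell$ moves with velocity $h(-\ell)/\ell$.
Hence $G'(0)=-S_K(w)$, and by dominated convergence $(\e G)'(0)=-\e S_K(w)$.
On the other hand,
\[\e\, G(\varepsilon)=\int_J\sum_{z\in K}\p\big(B(z+u)-B(z)<b_u-\varepsilon h(u)\text{ for all }u\in I\big)\dd p.\]
Differentiating this expression gives~\eqref{eq:rice}.

Take $h(u)=\min\{u^+,m\}$, so that $w=w_m$ and $W(h(\cdot-z))=\zeta(z+m)-\zeta(z)$.
Then~\eqref{eq:rice} and~\eqref{eq:mean}, applied to the increments around $z$, give the first identity in~\eqref{eq:conj}.
If $m$ exceeds the diameter of $K$, then $S_K(w_m)=S_K(1)$ and $a_K(p)+m>\max K$.
The increments of $\zeta$ to the right of $\max K$ are independent of $a_K(p)$, so $\e\,\zeta(a_K(p)+m)=0$.
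This gives the second identity.
\end{proof}

\subsection{Passage to the limit}
We consider two models:
\begin{align}
K&=\R,& f(u)&=-u^2/2,& J&=[0,1];\tag{M1}\label{M1}\\
K&=[0,\infty),& f(u)&=0,& J&=[-1,-1/e].\tag{M2}\label{M2}
\end{align}
In~\eqref{M1}, $a_K(p)$ is the maximizer $a(p,1)$ of~\eqref{eq:hopf}.
In both models Corollary~\ref{cor:confine} applies, with $P=J$ and $\alpha=1/3$, to every closed subset of $K$ containing $0$.

Let $K'\subset K$ be finite and contain $0$.
The barrier~\eqref{eq:b} for $K'$ satisfies
\begin{equation}\label{eq:Theta}
b_u\geq-(1+|z|)^2|u|^H,\qquad p\in J.
\end{equation}
Indeed, in~\eqref{M1} we have $b_u=(z-p)u+u^2/2\geq-\min\{|z-p||u|,|z-p|^2\}$.
In~\eqref{M2} we have $b_u=|p|u$ with $u\geq-z$.

Apply~\eqref{eq:rice} with $h(u)=u\ind{m\leq u<em}$.
By Lemma~\ref{lem:barrier}(a) and~\eqref{eq:Theta}, the expected number of jumps with size in $[m,em)$ is at most $Cm^{1-H}\e(1+M)^2$.
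Summing over scales, we obtain
\begin{equation}\label{eq:smalljumps}
\e\, S_{K'}(\mathbf 1_{(0,m]})\leq Cm^{1-H},\qquad m>0,
\end{equation}
uniformly in $K'$.

\begin{proposition}\label{prop:limit}
In either model, let $K_n\subset K$ be finite sets containing $0$, such that $\operatorname{dist}(u,K_n)\to0$ for every $u\in K$.
Then $S_{K_n}(w)\to S_K(w)$ in $L^1$ for every bounded continuous $w$.
Moreover, the identities~\eqref{eq:conj} hold for $K$.
\end{proposition}
\begin{proof}
Put $Y=B+f$.
We first show that a.s.\ there is no slope with three maximizers over $K$.
Such maximizers would lie in disjoint compact intervals $I_1<I_2<I_3$ with rational endpoints, contained in $K$.
Take a test function $h$ equal to $1$ on $I_2$ and to $0$ on $I_1\cup I_3$.
Write $B=B'+N(h-h(0))$, where $N=W(h)/\|h\|^2$ is independent of $B'$.
The difference of the maxima of $Y(u)+pu$ over $I_3$ and over $I_1$ is strictly increasing in $p$ and does not involve $N$.
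So it vanishes for a single $p$, determined by $B'$.
For this $p$, the maximum over $I_2$ equals the other two for only one value of $N$, which has probability zero.
The same argument with two intervals gives the familiar fact~\cite{KP} that for a fixed $p$ the maximizer is a.s.\ unique.

Together with Corollary~\ref{cor:confine}, this shows that $\cC(K,f,J)$ a.s.\ consists of the successive values $u_0<\cdots<u_j$ of $a_K$ on $J$.
Each of them is the unique maximizer for some slope in $J$.
All maximizers over $K_n$ are bounded by $M$, and their limit points along converging slopes are maximizers over $K$.

Let $\varepsilon$ be less than a quarter of the smallest spacing of the $u_i$.
For large $n$, the values of $a_{K_n}$ on $J$ then lie within $\varepsilon$ of $\{u_0,\ldots,u_j\}$, and each $u_i$ is approached.
By monotonicity, exactly one jump of $a_{K_n}$ leads from the neighbourhood of $u_{i-1}$ to that of $u_i$, and its size tends to $u_i-u_{i-1}$.
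All other jumps have size at most $2\varepsilon$.
Hence, for every fixed $m>0$, a.s.
\[|S_{K_n}(w)-S_K(w)|\leq o(1)+\|w\|_\infty S_{K_n}(\mathbf 1_{(0,m]}).\]
By~\eqref{eq:smalljumps} we get convergence in probability.
Second moments are bounded by Corollary~\ref{cor:confine}, so the convergence holds in $L^1$.

Finally, $a_{K_n}(p)\to a_K(p)$ a.s.\ for each $p\in J$.
The variable $\sup_{|u|\leq M+m}|\zeta(u)|$ is integrable by~\eqref{eq:M} and Cauchy--Schwarz.
So we may pass to the limit on both sides of~\eqref{eq:conj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
In model~\eqref{M1} we have $\e S_K(w)=\int w\,\dd\nu$.
Since $(B,\zeta)$ has stationary increments and $\e\,\zeta(p)=0$, the integrands in~\eqref{eq:conj} do not depend on $p$.
Thus Proposition~\ref{prop:limit} gives~\eqref{eq:formula}.
Applied to a continuous $w$ with $\mathbf 1_{(0,m]}\leq w\leq\mathbf 1_{(0,2m]}$, it also turns~\eqref{eq:smalljumps} into the upper bound in~\eqref{eq:small}.

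For the lower bound, choose $z_0$ with $\p(M\leq z_0)\geq1/2$.
Let $c,L$ be given by Lemma~\ref{lem:barrier}(b) for $\Theta=(1+z_0)^2$.
Fix $m\leq1$ so small that $(z_0+2)m\leq cm^H$, and let $K_n=(m/n)\Z\cap[-n,n]$.
For large $n$, all $z\in K_n$ with $|z|\leq z_0$ and all $p\in J$, we have $m\in I$ and $b_m\leq(z_0+2)m$.
So Lemma~\ref{lem:barrier}(b) applies to these $z$.
Using~\eqref{eq:rice} with $h(u)=|u|\ind{m/L\leq|u|\leq Lm}$ we get
\[2\,\e\, S_{K_n}(\mathbf 1_{[m/L,Lm]})\geq\tfrac12\cdot\frac mL\cdot cm^{-H}.\]
Proposition~\ref{prop:limit} now yields $\nu(0,2Lm]\geq cm^{1-H}/(4L)$ for all small $m$.
By monotonicity this proves the lower bound in~\eqref{eq:small}.
\end{proof}

\section{Application to sampled fractional Brownian motion}\label{sec:faces}
Let $F_n$ be the number of faces of the least concave majorant of the points $(k,B(k))$, $0\leq k\leq n$.
For $H=1/2$ it is classical that $\e F_n=1+1/2+\cdots+1/n$, see~\cite{SA}.

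\begin{theorem}\label{thm:faces}
Let $a_+$ be the maximizer of $B(u)-u$ over $u\geq0$, and put $\kappa_H=\e\,\zeta(a_+)$.
Then $0<\kappa_H<\infty$ and
\[\frac{F_n}{\log n}\to2(1-H)\kappa_H\qquad\text{in }L^1.\]
\end{theorem}
\begin{proof}
Take $f=0$, $K=[0,\infty)$ and $K_n=\{0,\ldots,n\}$.
Faces of slope $s$ correspond to jumps of $a_{K_n}$ at $p=-s$.
By time reversal, the numbers of faces with positive and with negative slope have the same law, and a.s.\ no face is horizontal.
So it suffices to show that the former, divided by $\log n$, tends to $(1-H)\kappa_H$ in $L^1$.

Let $N_i$ and $N_{n,i}$ be the numbers of jumps of $a_K$ and $a_{K_n}$ with $s\in(e^{-i-1},e^{-i}]$.
By scaling, $\e\,\zeta(a_K(-s))=\kappa_H/s$.
Proposition~\ref{prop:limit} for model~\eqref{M2} therefore gives $\e N_0=\kappa_H<\infty$.
Put $r_i=e^{i/(1-H)}$.
Then $N_i$ is the variable $N_0$ computed from the path $r_i^{-H}B(r_i\,\cdot)$.
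This rescaling is a shift of the stationary Gaussian process $e^{-Hx}B(e^x)$ of Lamperti~\cite{lamperti}, which is mixing by~\eqref{eq:decay}.
Hence $(N_i)_{i\in\Z}$ is stationary and ergodic, and $j^{-1}\sum_{0\leq i<j}N_i\to\kappa_H$ in $L^1$.

If $\kappa_H$ were zero, the step function $a_K$ would be constant on $(-\infty,0)$.
Scaling would then force $a_+=0$ a.s., which is impossible since $\p(B(1)>1)>0$.

By the same rescaling, $(N_{n,i},N_i)$ has the law of $(S_{K'}(1),S_K(1))$ in model~\eqref{M2} with $K'=r_i^{-1}K_n$.
So $\e|N_{n,i}-N_i|$ is bounded by Corollary~\ref{cor:confine}.
By Proposition~\ref{prop:limit} it tends to $0$ when $i\to\infty$ and $n/r_i\to\infty$.
With $j_n=\lfloor(1-H)\log n\rfloor$ we conclude that
\[\frac1{j_n}\sum_{0\leq i<j_n}N_{n,i}\to\kappa_H\qquad\text{in }L^1.\]

The remaining positive slopes are handled by~\eqref{eq:conj}.
The expected number of faces with slope in $(0,e^{-j_n}]$ is at most $e^{-j_n}\e\sup_{[0,n]}|\zeta|\leq C$.
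The expected number with slope greater than $1$ is at most
\[\int_1^\infty\sum_{k\geq1}\e\big[|\zeta(k)|\ind{B(k)\geq sk}\big]\dd s\leq C\int_1^\infty\sum_{k\geq1}k^{1-H}\exp(-s^2k^{2-2H}/4)\,\dd s<\infty.\qedhere\]
\end{proof}

For $H=1/2$ we have $\kappa_H=\e\max_{u\geq0}(B(u)-u)+\e\, a_+=1/2+1/2=1$, in agreement with the classical result.

\section{Extensions and comments}\label{sec:comments}
\subsection{Other fields}
The proof of Theorem~\ref{thm:main} uses the law of $B$ only through~\eqref{eq:CM} and Lemma~\ref{lem:cone}.
The lemma holds, with the same proof, for every continuous stationary Gaussian field whose spectral density is at least $c(1+|\omega|)^{-d-2H}$ for some $H<1$.
Theorem~\ref{thm:main} and Corollary~\ref{cor:poly} thus extend to such fields, including Mat\'ern fields of smoothness less than one.
Since the bound is uniform in $f$, the drift may also be any continuous random field independent of $B$.

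Some roughness is necessary.
If the field is twice continuously differentiable, then with positive probability a sufficiently strong parabolic drift makes it strictly concave on $K$, and then every interior point is a contact point.

\subsection{Remaining questions}
We have not shown that $m^{H-1}\nu(0,m]$ converges as $m\downarrow0$, although~\eqref{eq:formula} reduces this to the behaviour of $\zeta$ near the maximizer $a$.
The small-mass behaviour of the tessellation in dimensions $d\geq2$ is also not addressed here.
Finally, we know no closed form for $\e\,\zeta(a)$ or $\kappa_H$ when $H\neq1/2$.

\begin{thebibliography}{99}
\bibitem{abramson} J.~Abramson. Structure of shocks in Burgers turbulence with L\'evy noise initial data. \emph{J. Stat. Phys.} 152, 2013.
\bibitem{AT} R.~J. Adler and J.~E. Taylor. \emph{Random Fields and Geometry}. Springer, 2007.
\bibitem{AD} F.~Aurzada and S.~Dereich. Universality of the asymptotics of the one-sided exit problem for integrated processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49, 2013.
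\bibitem{AE} M.~Avellaneda and W.~E. Statistical properties of shocks in Burgers turbulence. \emph{Comm. Math. Phys.} 172, 1995.
\bibitem{bertoin} J.~Bertoin. Structure of shocks in Burgers turbulence with stable noise initial data. \emph{Comm. Math. Phys.} 203, 1999.
\bibitem{bogachev} V.~I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.
\bibitem{DH} D.~Dadush and S.~Huiberts. A friendly smoothed analysis of the simplex method. \emph{SIAM J. Comput.} 49, 2020.
\bibitem{FM} L.~Frachebourg and Ph.~A. Martin. Exact statistical properties of the Burgers equation. \emph{J. Fluid Mech.} 417, 2000.
\bibitem{gro83} P.~Groeneboom. The concave majorant of Brownian motion. \emph{Ann. Probab.} 11, 1983.
\bibitem{gro89} P.~Groeneboom. Brownian motion with a parabolic drift and Airy functions. \emph{Probab. Theory Related Fields} 81, 1989.
\bibitem{gro11} P.~Groeneboom. Vertices of the least concave majorant of Brownian motion with parabolic drift. \emph{Electron. J. Probab.} 16, 2011.
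\bibitem{harge} G.~Harg\'e. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. \emph{Probab. Theory Related Fields} 130, 2004.
\bibitem{KP} J.~Kim and D.~Pollard. Cube root asymptotics. \emph{Ann. Statist.} 18, 1990.
\bibitem{lamperti} J.~Lamperti. Semi-stable stochastic processes. \emph{Trans. Amer. Math. Soc.} 104, 1962.
\bibitem{molchan97} G.~M. Molchan. Burgers equation with self-similar Gaussian initial data: tail probabilities. \emph{J. Stat. Phys.} 88, 1997.
\bibitem{molchan03} G.~M. Molchan. Linear problems for a fractional Brownian motion: group approach. \emph{Theory Probab. Appl.} 47, 2003.
\bibitem{molchan17} G.~M. Molchan. The inviscid Burgers equation with fractional Brownian initial data: the dimension of regular Lagrangian points. \emph{J. Stat. Phys.} 167, 2017.
\bibitem{monch} C.~M\"onch. Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion. arXiv:2607.21374, 2026.
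\bibitem{prekopa} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
\bibitem{ryan} R.~Ryan. The statistics of Burgers turbulence initialized with fractional Brownian noise data. \emph{Comm. Math. Phys.} 191, 1998.
\bibitem{SAF} Z.-S. She, E.~Aurell and U.~Frisch. The inviscid Burgers equation with initial data of Brownian type. \emph{Comm. Math. Phys.} 148, 1992.
\bibitem{SA} E.~Sparre Andersen. On the fluctuations of sums of random variables II. \emph{Math. Scand.} 2, 1954.
\bibitem{VB} P.~Valageas and F.~Bernardeau. Density fields and halo mass functions in the geometrical adhesion toy model. \emph{Phys. Rev. D} 83, 2011.
\bibitem{VDFN} M.~Vergassola, B.~Dubrulle, U.~Frisch and A.~Noullez. Burgers' equation, Devil's staircases and the mass distribution for large-scale structures. \emph{Astron. Astrophys.} 289, 1994.
\end{thebibliography}
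\end{document}
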